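\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Ec}{\mathcal E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\AV}[1]{[\![#1]\!]}

\title{The coalescent structure of semi-pushed fronts\\ in two and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

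\begin{document}
\maketitle

\begin{abstract}
Let a population spread across a lattice, with crowding increasing both mortality and dispersal, and sample $k$ individuals from its front. How are they related, and where did their ancestors live? We answer this question, in the limit of large carrying capacity, throughout the semi-pushed regime of the model in dimensions two and three. This regime is described by an exponent $\alpha\in(1,2)$, and in dimension $d+1$ our results hold whenever also $\alpha<1+2/d$. The front converges to a multiple of the logarithm of the solution to the stochastic heat equation with multiplicative $\alpha$-stable noise. Jointly, the ancestral lineages converge to directed polymers in the same noise, which merge, possibly many at a time, when they pass through the same atom. We give an explicit $k$-spine formula for the law of the tree, and an elementary construction. The population is locally regulated and has no branching property. We use instead an exact conservation law for reproductive value, together with a scale-invariant local equilibrium estimate.
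\end{abstract}

\section{Introduction}

Consider a population on a lattice of dimension $d+1$, with room for about $N$ individuals at each site. Individuals reproduce at a constant rate, and crowding makes them more likely both to die and to leave. Started from a hyperplane, the population advances as a travelling front. After a long time, pick $k$ individuals from the front and follow their ancestors backwards. We would like to know where these lineages go, and when and how they merge.

For Galton--Watson processes the corresponding question was answered by Harris, Johnston and Roberts \cite{HJR}. They found that the fluctuations of the population size shape the genealogy, and they dealt with those fluctuations by a change of measure with $k$ spines. They named spatial models and infinite variance as directions for further work. A front raises both issues at once. The population size is replaced by a random field, and rare excursions ahead of the front produce families of infinite variance even though every birth is binary. There is also a new difficulty, which is that individuals interact.

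In one dimension, Birzu, Hallatschek and Korolev \cite{BHK1,BHK2} predicted that fronts fall into three classes. Between the pulled and the fully pushed fronts lie the \emph{semi-pushed} fronts, indexed by $\alpha\in(1,2)$, whose lineages should undergo multiple mergers on the time scale $N^{\alpha-1}$. This has been proved for one-dimensional branching Brownian motions designed to imitate such fronts \cite{Tou,FST}. Real populations, however, usually spread in two or three dimensions, where the shape of the front steers the lineages \cite{Hal}. We find the following picture for semi-pushed fronts.
\begin{itemize}
\item In the plane, lineages wander a distance $W\asymp N^{(\alpha-1)/(3-\alpha)}$ along the front, and merge on the time scale $W^2$.
\item In three dimensions the same holds with $W\asymp N^{(\alpha-1)/(4-2\alpha)}$. When $\alpha=3/2$, for example, the one-dimensional time scale $N^{1/2}$ becomes $N^{2/3}$ in the plane and $N$ in space.
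\item On these scales the displacement of the front is a multiple of $\log Z$, where
\begin{equation}\label{SHE}
\partial_tZ=D\Delta Z+Z\dot\xi,\qquad Z_0=1,
\end{equation}
and $\dot\xi$ is a space-time $\alpha$-stable noise with positive atoms. Each atom is the family of a single pioneer. Lineages are drawn towards the atoms, and those that reach the same atom merge.
\end{itemize}
Our main result, Theorem \ref{genthm}, gives the joint limit law of the front and the spatial genealogy of a sample of any size.

Three ideas go into the proof. The first is that in our model an individual at distance $x$ along the direction of travel has reproductive value exactly proportional to $e^{\la x}$, however crowded it is. The second is a local equilibrium estimate that holds at all heights of the front simultaneously. It controls the tall, narrow peaks left by successful pioneers, and it is what allows us to reach every $\alpha<\min(2,1+2/d)$. The third is a spine decomposition of the limit, obtained as an identity between measures on the noise. It identifies the genealogy even though all moments of order two and higher are infinite.

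In Section \ref{results} we state our results, construct the limit and give a heuristic explanation. Section \ref{discussion} compares them with earlier work. We collect basic estimates in Section \ref{tools}, prove local equilibrium in Section \ref{local}, and derive a limiting martingale problem in Section \ref{mart}. In Section \ref{spines} we solve it using spines and complete the proofs.

\section{Results}\label{results}

Fix $d\ge1$ and $r,b>0$. Let $\T=(\R/\Z)^d$, and let $\T_W\subset\T$ be the grid of mesh $1/W$. The sites are the points $z=(x,y)\in\Z\times\T_W$. Each has $2d+2$ nearest neighbours, and the sites with a given $y$ form a \emph{row}. If $n(z)$ individuals occupy $z$, then $u(z)=n(z)/N$ is the density there. Each individual at $z$
\begin{itemize}
\item gives birth to one child at $z$ at rate $r$;
\item dies at rate $ru(z)$;
\item jumps to each neighbouring site at rate $1+bu(z)$.
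\end{itemize}
We start with $N$ individuals at each site with $x=0$, and none elsewhere.

Define $\la>0$, the speed $c$ and a strictly convex function $\varkappa$ by
\[
2(\cosh\la-1)=\frac rb,\qquad c=\frac{r(1+b)}{b\la},\qquad \varkappa(a)=r+2(\cosh a\la-1)-a\la c .
\]
Then $\varkappa(1)=0$, and we let $\alpha$ be the other zero of $\varkappa$. We assume throughout that
\begin{equation}\label{ass}
1<\alpha<\alpha_*:=\min(2,1+2/d),\qquad W^2(NW^d)^{1-\alpha}\to\kappa\in(0,\infty)\quad\text{as }N\to\infty .
\end{equation}
Since $\alpha\to b$ as $r\to0$, every $\alpha\in(1,2)$ occurs. We speed time up by the factor $W^2$, so that $u_t$ is the density at original time $W^2t$, and we write $\zeta=x-cW^2t$ for position in the moving frame. We also fix a horizon $T_0<\infty$.

\subsection{The front}\label{frontsec}

The deterministic version of the model has a strictly decreasing travelling wave $U:\R\to(0,1)$ of speed $c$, which satisfies $\sum_xe^{\la(x-s)}U(x-s)=1$ for every $s$; see Lemma \ref{wave}. We therefore define
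\[
Z^N_t(y)=\sum_xe^{\la\zeta}u_t(x,y),\qquad h^N_t(y)=\la^{-1}\log Z^N_t(y),
\]
and think of $h^N_t(y)$ as the displacement of the front in row $y$. Functions on $\T_W$ are extended to $\T$ as step functions.

To describe the limit, set
\[
D=\frac{c}{2\sinh\la},\qquad \nu(dm)=\frac{\gamma\alpha(\alpha-1)}{\Gamma(2-\alpha)}\,m^{-1-\alpha}\,dm\quad\text{on }(0,\infty),
\]
where $\gamma\in(0,\infty)$ is the multiple of $\kappa$ given in \eqref{gamma}. Brownian motions on $\T$ will have generator $D\Delta$ and transition density $p_t$. Let $\xi$ be a Poisson process of \emph{atoms} $(s,y,m)$ with intensity $ds\,dy\,\nu(dm)$. For $\eps\in\{1,\frac12,\frac13,\dots\}$, put $c_\eps=\int_\eps^\infty m\,\nu(dm)$ and define recursively
\begin{equation}\label{Zeps}
Z^{(\eps)}_t(y)=e^{-c_\eps t}+\sum_{(s,y',m)\in\xi:\ s<t,\ m>\eps}m\,Z^{(\eps)}_s(y')\,e^{-c_\eps(t-s)}p_{t-s}(y-y').
\end{equation}
This solves \eqref{SHE} when only the compensated atoms larger than $\eps$ are kept. Let $Z_t(y)$ be its limit as $\eps\to0$ if the limit exists and is finite, and $0$ otherwise.

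\begin{thm}[The front]\label{frontthm}
The field $Z$ solves \eqref{SHE} and is almost surely positive almost everywhere. For each $\beta\in[1,\alpha_*)$, $Z^N$ converges in distribution to $Z$ in $L^\beta([0,T_0]\times\T)$. Moreover
\[
\sum_xe^{\la\zeta}\big|u_t(x,y)-U(\zeta-h^N_t(y))\big|\to0
\]
in measure with respect to $\P\otimes dt\otimes dy$.
\end{thm}

\subsection{The genealogy of a sample}

Fix $k\ge1$. At time $T$, choose $k$ sites independently and uniformly from the hyperplane $x=\lfloor cW^2T\rfloor$, and choose one individual uniformly from each. (The proof will show that these sites are occupied with probability tending to one.) For $t\le T$, let $Y^N_j(t)\in\T$ be the row of the ancestor of the $j$th individual at time $t$. Let $\Pi^N(t)$ be the partition of $\{1,\dots,k\}$ in which two indices share a block if they have the same ancestor at time $t$.

We describe the limit through a $\sigma$-finite measure $\Q^{k,T}$, built forwards in time.
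\begin{itemize}
\item Sum over all sequences $\pi_0,\dots,\pi_n$ of partitions of $\{1,\dots,k\}$, with $n\ge0$, such that $\pi_n$ consists of singletons and $\pi_i$ is obtained by breaking one block of $\pi_{i-1}$ into $j_i\ge2$ blocks.
\item Choose split times $0<s_1<\dots<s_n<T$ according to Lebesgue measure, and sizes $m_i$ according to $m^{j_i}\nu(dm)$. Let $\Pi(t)$ start at $\pi_0$ and jump to $\pi_i$ at time $s_i$.
\item Each block is a \emph{spine} which moves as an independent Brownian motion. The blocks of $\pi_0$ start at independent uniform points. Those created at time $s_i$ start at the position $y_i$ of their parent. Let $Y_j(t)$ be the position of the block containing $j$.
\item Let $\xi$ consist of a Poisson process of intensity $ds\,dy\,\nu(dm)$ up to time $T$, the atoms $(s_i,y_i,m_i)$, and further atoms laid along each spine, independently, at rate $ds\,m\,\nu(dm)$.
\end{itemize}
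With the convention $1/0=0$, define $\P^{k,T}$ by
\begin{equation}\label{main}
\frac{d\P^{k,T}}{d\Q^{k,T}}=\prod_{i=1}^nZ_{s_i}(y_i)^{j_i-1}\prod_{j=1}^k\frac1{Z_T(Y_j(T))},
\end{equation}
where $Z$ is computed from $\xi$ as in Section \ref{frontsec}.

\begin{thm}[The genealogy]\label{genthm}
For almost every $T$, $\P^{k,T}$ is a probability measure under which $\xi$ is Poisson with intensity $ds\,dy\,\nu(dm)$. Fix $0<t_1<\dots<t_\ell<T_0$, and let the sampling time $T$ be independent of the population, with any probability density on $(t_\ell,T_0)$. Then
\[
\Big(T,\ Z^N\ind_{[0,T]},\ \big(\Pi^N(t_l),Y^N(t_l)\big)_{l\le\ell},\ Y^N(T)\Big)
\]
converges in distribution, with the second coordinate in $L^\beta$ for any $\beta\in[1,\alpha_*)$. Conditionally on $T$, the limit is the corresponding vector under $\P^{k,T}$.
\end{thm}

\begin{ex}
Write $\Q_{s,m}$ for the probability law described above when a single spine splits into $k$ spines at time $s$ and position $y$, with size $m$. In the limit, the probability that all $k$ lineages merge in a single event, and do so after time $t$, is
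\[
\int_t^Tds\int_0^\infty m^k\nu(dm)\ \Q_{s,m}\bigg[\frac{Z_s(y)^{k-1}}{Z_T(Y_1(T))\cdots Z_T(Y_k(T))}\bigg].
\]
For $k=2$ this gives the law of the time of the most recent common ancestor.
\end{ex}

\subsection{Construction of the scaling limit}

There is a simple way to draw the tree backwards in time. Fix $\xi$ and $\eps$. A point $(t,y)$ chooses one term on the right of \eqref{Zeps}, with probability proportional to its value. If it chooses the term of an atom $(s,y',m)$, join $(t,y)$ to $(s,y')$ by a Brownian bridge. If it chooses the first term, run a free Brownian motion from $(t,y)$ back to time $0$.

Let $k$ independent uniform points at time $T$, and all the atoms larger than $\eps$, make these choices independently, once each. Following the choices from the $k$ points gives $k$ lineages. Each is a directed polymer, and lineages merge when they reach the same atom.

\begin{thm}[Coalescing polymers]\label{conthm}
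For almost every $T$ and every $\eps_0>0$, the joint law of these lineages, their partition process, and the atoms larger than $\eps_0$ up to time $T$ converges in total variation, as $\eps\to0$, to the corresponding law under $\P^{k,T}$.
\end{thm}

\subsection{Heuristic explanation}

Give an individual the weight $w=e^{\la\zeta}/(NW^d)$, so that $Z^N$ is the density of weight. Crowding destroys weight through deaths, but it creates weight through extra jumps, since $e^{\la x}$ is convex. The value of $\la$ is the one at which these effects cancel. Total weight is therefore a martingale, and it spreads diffusively along the front.

Without crowding, the descendants of an individual of weight $w$ would eventually have weight $w\Wc$, where $\P(\Wc>v)\asymp v^{-\alpha}$. The front carries of order $NW^d$ individuals per unit volume of $\T$, each of weight about $Z/(NW^d)$, and they are renewed at rate $W^2$. Families of weight greater than $mZ$ should thus appear at a rate of order
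\[
W^2\cdot NW^d\cdot(mNW^d)^{-\alpha}\approx\kappa m^{-\alpha}.
\]
This explains \eqref{ass} and \eqref{SHE}. Such a family has a single founder, so lineages that enter it merge. An atom entered by $j$ lineages and left by one contributes $(mZ)^j/Z$ in the construction above, which explains \eqref{main}.

\section{Further discussion of the results}\label{discussion}

\subsection{Comparison with earlier work}

The closest rigorous work that we know of is one-dimensional. Building on \cite{BBS}, Tourniaire \cite{Tou} studied a branching Brownian motion with absorption and a prescribed inhomogeneous branching rate, and obtained an $\alpha$-stable branching limit. Foutel-Rodier, Schertzer and Tourniaire \cite{FST} found its genealogy. In these models the particles are independent and there is no interface. For interacting models, see Etheridge and Penington \cite{EP} on Kingman genealogies in bistable waves, and \cite{EFHP} on fluctuations of fully pushed fronts. Fronts driven by density-dependent dispersal were studied in \cite{BMHK} and \cite{EKLRT}.

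In two dimensions, the connection between lineages, rough fronts and directed polymers is well established in the physics literature, in the setting of the KPZ equation \cite{Hal,CKNB,EK}. Theorems \ref{frontthm} and \ref{genthm} show that on the scale \eqref{ass} a semi-pushed front obeys a different equation, with jumps, and that its lineages merge at those jumps. We know of no earlier limit theorem for semi-pushed fronts in more than one dimension.

Equation \eqref{SHE} goes back to \cite{SLB}. The approximation \eqref{Zeps} and the single continuum polymer are due to Berger and Lacoin \cite{BL}, who work on $\R^d$. They show that for stable noise the limit vanishes when $\alpha\ge1+2/d$, so our range of $\alpha$ is the natural one. Formula \eqref{main} follows the idea of \cite{HJR}, developed for heavy tails in \cite{HJP}: bias the population so that the spines become simple, then divide by the population size. The factors $Z_{s_i}(y_i)^{j_i-1}$ come from the interaction.

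If $Z$ is nearly flat, an atom of size $m$ replaces a fraction $m/(1+m)$ of the front. The image of $\nu$ under this map gives the merger rates of the Beta$(2-\alpha,\alpha)$-coalescent. This agrees with the one-dimensional prediction of \cite{BHK2}.

\subsection{Scope of the method}

The conservation law holds for all $r$ and $b$, but it uses the fact that mortality and dispersal depend on density in the same way. Weighted conservation laws of this kind were used for deterministic nonlinear diffusions by Kamin and Rosenau \cite{KR}; see also \cite{DK}. We expect the same limits for other semi-pushed fronts, but do not prove this. We work on a torus of arbitrary fixed macroscopic size. Our local equilibrium estimates are averaged over time, which is why the sampling time has a density.

\section{Reproductive value}\label{tools}

Fix $\beta\in(\alpha,\alpha_*)$. Since $d(\beta-1)<2$ and $W$ is of the order of a positive power of $N$, we may fix $q\in(1,\alpha)$ so close to $1$ that
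\begin{equation}\label{qchoice}
N^{\beta-\beta/q}\,W^{d(\beta-1)-2}\to0 .
\end{equation}
Until we take limits, we drop the superscript $N$. We write $\av g=\int_\T g$, and $\Delta_0$ for the unscaled graph Laplacian of $\T_W$. Constants $C$ do not depend on $N$.

\subsection{The conservation law}

For a function $F$ of time and the configuration, let $\Lc F$ be its drift per unit of original time, so that $F-W^2\int\Lc F\,dt$ is a local martingale. Put $\Phi(u)=u+bu^2$. Then $ru(1-u)=\la cu-(r/b)\Phi(u)$ and $\sum_{z'\sim z}e^{\la\zeta'}=(2d+2+r/b)e^{\la\zeta}$, so
\begin{equation}\label{cons}
\Lc\big(e^{\la\zeta}u(z)\big)=\sum_{z'\sim z}\big(e^{\la\zeta}\Phi(u(z'))-e^{\la\zeta'}\Phi(u(z))\big).
\end{equation}
In particular $\av Z$ is a non-negative local martingale started from $1$. More generally, let $S_a(y)=\sum_xe^{a\la\zeta}u(x,y)$ and $I(a)=2b(\cosh a\la-1)-r$. Then $I(1)=0$, $I(a)>0$ for $a>1$, and
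\begin{equation}\label{Sa}
\Lc S_a=\varkappa(a)S_a+I(a)\sum_xe^{a\la\zeta}u^2+\Delta_0\sum_xe^{a\la\zeta}\Phi(u).
\end{equation}
We abbreviate $S=S_q$. If $w_i=e^{\la\zeta_i}/(NW^d)$ is the weight of individual $i$, then $\sum_iw_i^a=(NW^d)^{1-a}\av{S_a}$.

We will compare two profiles using the following identity. If $g$ is a bounded function of the site with $\sum_z e^{\la\zeta}|g(z)|<\infty$, and $\omega$ is a function of the row, then exchanging $z$ and $z'$ in the first term gives
\begin{multline}\label{kato}
\sum_z\omega(y)\ind_{g(z)>0}\sum_{z'\sim z}\big(e^{\la\zeta}g(z')-e^{\la\zeta'}g(z)\big)\\
=-\sum_{z'}\sum_{z\sim z'}\omega(y')e^{\la\zeta'}|g(z)|\,\big|\ind_{g(z)>0}-\ind_{g(z')>0}\big|+\sum_ze^{\la\zeta}g(z)_+\,\Delta_0\omega(y).
\end{multline}

The next two lemmas are proved in the appendix.

\begin{lem}\label{wave}
There is a strictly decreasing $C^1$ function $U:\R\to(0,1)$ such that, for each $h$, the profile $U_h=U(\zeta-h)$ satisfies \eqref{cons}, with $\Lc$ the derivative in original time. Moreover
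\[
\sum_xe^{\la\zeta}U_h=e^{\la h},\qquad\sum_xe^{q\la\zeta}U_h\le Ce^{q\la h},\qquad 1+b\int_\R e^{\la s}U(s)^2\,ds=D .
\]
\end{lem}

We set $U_{-\infty}=0$. By monotonicity, $\sum_xe^{\la\zeta}|U_h-U_{h'}|=|e^{\la h}-e^{\la h'}|$.

\begin{lem}\label{crowd}
The probability that $u$ exceeds $2$ at some site before time $T_0$ tends to zero.
\end{lem}

Fix $K\ge2$, on which constants may depend, and let
\[
\tau=\tau_K=T_0\wedge\inf\{t:\av{Z_t}>K\text{ or }\max_zu_t(z)>2\}.
\]
Then $\P(\tau<T_0)\le1/K+o(1)$. Before $\tau$ we have $Z\le KW^d$ and, for $a\in[1,2]$ and $L\ge0$,
\begin{equation}\label{elem}
e^{(a-1)\la\zeta}u\le CZ^{a-1},\qquad\sum_{x:|\zeta|>L}e^{\la\zeta}u\le Ce^{-\la L}+e^{-(q-1)\la L}S,\qquad Z\le CS^{1/q}.
\end{equation}
The last bound follows by splitting the sum at $e^{q\la\zeta}=S$.

Write $\AV g=\E\int_0^\tau\av{g_t}\,dt$. Convergence in measure and uniform integrability will refer to the finite measure $\AV{\,\cdot\,}$. Optional stopping shows that for non-negative $F,g,g'$,
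\begin{equation}\label{lyap}
\Lc F\le-\av g+\av{g'}\ \text{ before }\tau\quad\Longrightarrow\quad\AV g\le W^{-2}F_0+\AV{g'}.
\end{equation}

For $R\ge1$, let $\omega=\omega_R$ be the mass function of the random walk with generator $\Delta_0$, started at $0$ and stopped at an independent exponential time of mean $R$. Write $\omega*g(y)=\sum_v\omega(v)g(y-v)$. From $\omega-R\Delta_0\omega=\ind_{\{0\}}$ we get
\begin{equation}\label{omega}
\Delta_0\omega\le\omega/R,\qquad\omega(0)\ge\frac1{1+2dR},\qquad\omega(v)\ge\frac{\omega(v')}{2d+1}\quad\text{for }v\sim v'.
\end{equation}
By Chebyshev's inequality, half of the mass of $\omega$ lies on at most $CR^{d/2}$ points. Hence, with $\omega_*=1/(4CR^{d/2})$,
\begin{equation}\label{omegamass}
\sum_v\omega(v)\ind_{\omega(v)\ge\omega_*}\ge1/4 .
\end{equation}

\subsection{Individuals far ahead of the front}

Our first aim is to bound $\Ic=1+\AV{Z^\beta}$, which is finite for each $N$. We begin by controlling other quantities in terms of it. Let
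\[
Q=W^2\,\E\int_0^\tau\sum_iw_i^\beta\,dt .
\]

\begin{lem}\label{apriori}
We have $Q\le C\Ic^{\alpha/\beta}$, $\AV{S^{\beta/q}}\le C\Ic$, and $\sup_t\E[\sum_iw_i(t)^q;\,t<\tau]\le CN^{1-q}$.
\end{lem}

\begin{proof}
Up to and including time $\tau$ all weights are at most $e^\la K$, so
\[
F=\sum_i\big((e^\la K)^{\beta-\alpha}w_i^\alpha-w_i^\beta\big)\ge0 .
\]
Since $\varkappa(\alpha)=0<\varkappa(\beta)$, \eqref{Sa} and \eqref{elem} give
\[
\Lc F\le-\varkappa(\beta)\sum_iw_i^\beta+C(NW^d)^{1-\alpha}\av{Z^\alpha}.
\]
The first claim follows from \eqref{lyap}, \eqref{ass} and H\"older's inequality.

Next, $\varkappa(q)<0$. By \eqref{Sa}, \eqref{elem} and \eqref{omega}, for a large fixed $R$,
\[
\Lc(\omega*S)\le\tfrac12\varkappa(q)\,\omega*S+C\omega*Z^q .
\]
Each individual takes part in events at a bounded rate, and an event involving individual $i$ changes $\omega*S(y)$ by at most $C\omega(y-y_i)e^{q\la\zeta_i}/N$. For $s=\beta/q\in(1,2)$, the first-order Taylor remainder of $v\mapsto v^s$ is at most $C$ times the $s$th power of the increment. By Young's and Jensen's inequalities, therefore,
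\[
\Lc\av{(\omega*S)^s}\le-C^{-1}\av{(\omega*S)^s}+C\av{Z^\beta}+CN^{\beta-s}W^{d(\beta-1)}\sum_iw_i^\beta .
\]
The second claim follows from \eqref{lyap}, \eqref{qchoice} and $S\le C\omega*S$.

Finally, before $\tau$ we have $\av{Z^q}\le CW^{d(q-1)}$, and so $\Lc\av S\le\varkappa(q)\av S+CW^{d(q-1)}$. Optional stopping for $e^{-\varkappa(q)W^2t}\av{S_t}$ gives $\E[\av{S_t};t<\tau]\le CW^{d(q-1)}$, which is the third claim.
\end{proof}

\subsection{Labels}

We record ancestry with neutral labels in the torus $E=(\T\times\R/\Z)^\ell$. Initially all labels are $0$, and children inherit the label of their parent. At time $t_l$, each individual overwrites the $l$th coordinate of its label $e_i$ with its current row and an independent uniform mark. For continuous $f:E\to[0,1]$, put
\[
u^f(z)=\frac1N\sum_{i\text{ at }z}f(e_i),\qquad Z^f=\sum_xe^{\la\zeta}u^f,\qquad A^f=\sum_xe^{\la\zeta}(1+bu)u^f,\qquad B^f=\sum_xe^{\alpha\la\zeta}uu^f .
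\]
The calculation leading to \eqref{cons} gives, up to time $\tau$,
\begin{equation}\label{Zf}
dZ^f=W^2\Delta_0A^f\,dt+dM^f .
\end{equation}
We take all these fields to vanish for $t<0$. Then $M^f$, which we stop at $\tau$, is a martingale plus jumps at $0,t_1,\dots,t_\ell$ of bounded norm in $L^1(\T)$.

For a deterministic kernel $g$ on $[0,T_0]\times\T_W$, write $g\star M^f(t,y)=\int_{[0,t]}\av{g(t-s,y-\cdot)\,dM^f_s}$. An event involving individual $i$ changes the weight in at most two rows, by at most $e^\la w_i$. As $\beta\le2$, the Burkholder--Davis--Gundy inequality bounds the $\beta$th moment of a purely discontinuous martingale by the expected sum of the $\beta$th powers of its jumps. Applying it at each $(t,y)$ and integrating, we get
\begin{equation}\label{conv}
\E\|g\star M^f\|_\beta^\beta\le C(1+Q)\|g\|_\beta^\beta ,
\end{equation}
where $\|\cdot\|_\beta$ is the norm of $L^\beta([0,T_0]\times\T)$.

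\section{Local equilibrium}\label{local}

Let $\Nc(y)$ consist of $y$ and its neighbours in $\T_W$. With $h=\la^{-1}\log Z(y)$ and $\rho=Z^f(y)/Z(y)$, where $0/0=0$, define
\[
\delta(y)=\sum_{y'\in\Nc(y)}\sum_xe^{\la\zeta}|u(x,y')-U_h|,\qquad
\delta^f(y)=\delta(y)+\sum_{y'\in\Nc(y)}\sum_xe^{\la\zeta}|u^f(x,y')-\rho U_h| .
\]
Both are at most $C\sum_{y'\in\Nc(y)}Z(y')$.

\subsection{The shape of the front}

The next result is the main estimate of the paper. Deducing local equilibrium from the dissipation of $L^1$ distances is a classical idea; see for example \cite{Rez}. Here we need it in $L^\beta$, with no prior bound on the height of the front. We therefore use one entropy for each height, and switch it off in regions where the front is far below that height.

\begin{prop}\label{defect}
$\AV{\delta^\beta}=o(\Ic)$ as $N\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: an entropy for each height.} For $j\in\Z$, let $\varpi_j$ be the normal law with mean $j$ and variance $1$. Put
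\[
\eta_j(\zeta,u)=\int(u-U(\zeta-h))_+\,\varpi_j(dh),\qquad H_j(y)=\sum_xe^{\la\zeta}\eta_j(\zeta,u(x,y))\le Z(y).
\]
With $g_h(z)=\Phi(u(z))-\Phi(U(\zeta-h))$, define the dissipation
\[
\Dc_j(y)=\sum_{z'\text{ in row }y}\ \sum_{z\sim z'}e^{\la\zeta'}\int|g_h(z)|\,\ind_{g_h(z)g_h(z')<0}\,\varpi_j(dh).
\]
Since $U$ is strictly decreasing, $\partial_u\eta_j(\zeta,u)=\varpi_j\{h:U(\zeta-h)<u\}$ is jointly continuous, with values in $[0,1]$. Expand each jump of $\eta_j$ to first order. The first-order terms and the time derivative combine, by \eqref{cons} for $u$ and for $U_h$, into the left side of \eqref{kato} with $g=g_h$, integrated over $h$. Hence, for any $R\ge1$,
\begin{equation}\label{ent}
\Lc(\omega*H_j)\le-\omega*\Dc_j+\frac CR\,\omega*Z+C\omega*\mathcal R_j,\qquad\mathcal R_j=\sum_xe^{\la\zeta}u\,\chi_N(\zeta-j).
\end{equation}
The term $\mathcal R_j$ bounds the Taylor remainders. The deterministic function $\chi_N:\R\to[0,1]$ is a modulus of continuity of $\partial_u\eta_0$ over increments $1/N$, at a site and its neighbours, and it tends to zero locally uniformly.

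\emph{Step 2: profiles out of equilibrium dissipate.} Let $\sigma(y)=(\sum_{y'\in\Nc(y)}S(y'))^{1/q}$, so that $\delta\le C\sigma$ by \eqref{elem}. We claim that for each $\eps>0$ there is $b_\eps>0$ with the following property. If $\delta(y)>\eps\sigma(y)$ and $e^{\la j}\le\sigma(y)<e^{\la(j+1)}$, then
\begin{equation}\label{coer}
\Dc_j(y)\ge b_\eps e^{\la j}\qquad\text{and}\qquad\max_{y'\in\Nc(y)}H_j(y')\ge b_\eps e^{\la j}.
\end{equation}
Translating the configuration by one step in $x$ multiplies all of these quantities by $e^\la$ and increases $j$ by one. So we may take $j=0$, and also $cW^2t\in[0,1]$. The set of such times and of $[0,2]$-valued profiles on the rows $\Nc(y)$, subject to $\sigma\le e^\la$ and $\delta\ge\eps$, is compact for the norm $\sum e^{\la x}|u|$. On this set $\max H_0$ is continuous and positive, and $\Dc_0$ is lower semicontinuous by Fatou's lemma. It remains to see that $\Dc_0$ does not vanish there.

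Let $h(z)\in[-\infty,\infty]$ be the value of $h$ at which $g_h(z)$ changes from positive to negative. If $h(z)\ne h(z')$, then $g_h(z)g_h(z')<0$ on an interval. So $\Dc_0(y)=0$ forces $h(z)$ to be constant on the rows $\Nc(y)$. The constant is not $+\infty$, because $\sigma<\infty$. Thus all of these rows equal one $U_h$, and $\delta(y)=0$. This proves \eqref{coer}.

\emph{Step 3: summing over heights.} Let $G$ be a convex $C^2$ function with $G=0$ on $[0,1]$ and $G'=1$ on $[2,\infty)$. Set $a_j=b_\eps\omega_*e^{\la j}/(4d+2)$ and
\[
F=\Big\langle\sum_{j\in\Z}e^{(\beta-1)\la j}\,a_j\,G\Big(\frac{\omega*H_j}{a_j}\Big)\Big\rangle .
\]
Only those $j$ with $a_j<\omega*Z$ contribute to $G$ or to $G'$, and
\begin{equation}\label{geo}
\sum_{j:\,a_j<\omega*Z}e^{(\beta-1)\la j}\le C_\eps R^{d(\beta-1)/2}(\omega*Z)^{\beta-1}.
\end{equation}
In particular $F_0\le C_{\eps,R}$. The drift of $F$ is bounded by four terms: the three in \eqref{ent}, each multiplied by $G'$, and the Taylor remainder of $G$.

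For the first, let $y$ and $j$ be as in \eqref{coer}. By \eqref{omega}, $\omega*H_j(y+v)\ge2a_j$ whenever $\omega(v)\ge\omega_*$. So $G'=1$ at those points, and by \eqref{omegamass} the first term is at most $-C_\eps^{-1}\av{\delta^\beta\ind_{\delta>\eps\sigma}}$, with a constant that does not depend on $R$.

By \eqref{geo} and Jensen's inequality, the second term is at most $C_\eps R^{d(\beta-1)/2-1}\av{Z^\beta}$.

The third term, at a given row, is at most $o(1)(\omega*S)^{\beta/q}$ as $N\to\infty$ with $\eps$ and $R$ fixed, uniformly over configurations. To see this, translate so that $1\le(\omega*S)^{1/q}<e^\la$. Then only $j\le C_{\eps,R}$ contribute. Each $\omega*\mathcal R_j$ is at most $C$, and tends to zero uniformly by the tail bound in \eqref{elem}. Dominated convergence applies to the sum over $j$.

For the fourth, an event involving individual $i$ changes $\omega*H_j(y)$ by at most $v=C\omega(y-y_i)W^dw_i$. Since $1<\beta<2$, the resulting remainder is at most
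\[
C\sum_je^{(\beta-1)\la j}\min(v,v^2/a_j)\le C_{\eps,R}\,v^\beta .
\]
The fourth term is therefore at most $C_{\eps,R}W^{d(\beta-1)}\sum_iw_i^\beta$.

Now apply \eqref{lyap} and Lemma \ref{apriori}, and add $\AV{\delta^\beta\ind_{\delta\le\eps\sigma}}\le C\eps^\beta\Ic$. We obtain
\[
\limsup_{N\to\infty}\AV{\delta^\beta}/\Ic\le C\eps^\beta+C_\eps R^{d(\beta-1)/2-1}.
\]
The exponent of $R$ is negative. Let $R\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{Comparison with the heat equation}

On the lattice the wave is periodic in the moving frame, with period $T_N=1/(cW^2)$. We remove this oscillation by averaging, and write $\bar g_t=T_N^{-1}\int_0^{T_N}g_{t-s}\,ds$. Let $p^W$ be the transition density of $DW^2\Delta_0$ with respect to the uniform law on $\T_W$. We have $p^W_t\le Ct^{-d/2}$ for $t\le T_0$, so $\av{(p^W_t)^\beta}\le Ct^{-d(\beta-1)/2}$, which is integrable. By the local central limit theorem, $\bar p^{\,W}\to p$ in $L^\beta([0,T_0]\times\T)$.

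\begin{lem}\label{duhamel}
Let $e^f=A^f-DZ^f$. Each of
\[
\sup_{0\le s\le T_N}\AV{|Z^f_\cdot-Z^f_{\cdot-s}|^\beta},\qquad\AV{|\bar e^f|^\beta},\qquad\AV{|Z^f-\bar p^{\,W}\star M^f|^\beta}
\]
is at most $C\AV{(\delta^f)^\beta}+o(1+Q)$.
\end{lem}

\begin{proof}
Since $\av{Z^\beta}\le CW^{d(\beta-1)}$ before $\tau$, times $t<T_N$ contribute $o(1)$ to the first two quantities.

Let $\pi_a(s)=\sum_xe^{a\la(x-s)}U(x-s)^2$. For $a\in[1,2]$ this function is continuous and $1$-periodic, with mean $\int e^{a\la s}U(s)^2ds$. For each $y'\in\Nc(y)$,
\begin{equation}\label{Aeq}
\big|A^f(y')-Z^f(y)\big(1+b\pi_1(cW^2t+\la^{-1}\log Z(y))\big)\big|\le C\delta^f(y).
\end{equation}
In particular $|\Delta_0A^f|\le C\delta^f$. So \eqref{Zf} gives, for $s\le T_N\le t<\tau$,
\[
|Z^f_t-Z^f_{t-s}|\le C\bar\delta^f_t+|M^f_t-M^f_{t-s}| .
\]
The last increment is $g\star M^f$ for $g=W^d\ind_{[0,s)\times\{0\}}$, and $\|g\|_\beta^\beta\le CW^{d(\beta-1)-2}\to0$. The first bound now follows from \eqref{conv}.

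The approximation to $A^f$ in \eqref{Aeq} is a Lipschitz function of $(Z,Z^f)$ on $\{0\le Z^f\le Z\}$, uniformly in $t$, by the identity after Lemma \ref{wave}. If $(Z,Z^f)$ is frozen, its average over one period is $DZ^f$. So the second bound follows from the first, applied to $f$ and to $1$.

Finally, Duhamel's formula for \eqref{Zf}, averaged over a period, gives
\[
\bar Z^f_t=\bar p^{\,W}\star M^f(t)+\int_0^tW^2\Delta_0\,e^{(t-s)DW^2\Delta_0}\,\bar e^f_s\,ds,\qquad t<\tau .
\]
We use the following maximal regularity theorem \cite{Lam}. If $\mathcal A$ generates a symmetric Markov semigroup and $1<\beta<\infty$, then $g\mapsto\int_0^t\mathcal Ae^{(t-s)\mathcal A}g_s\,ds$ is bounded on space-time $L^\beta$. Applying it on the disjoint union of the $\T_W$ gives a bound that is uniform in $W$. Taking $g=\bar e^f\ind_{[0,\tau)}$, the third bound follows from the first two.
\end{proof}

\begin{prop}\label{tight}
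We have $\sup_N\Ic<\infty$. For each $f$, $\AV{(\delta^f)^\beta}\to0$, and the laws of $Z^f$ are tight in $L^\beta([0,T_0]\times\T)$.
\end{prop}

\begin{proof}
For $f=1$ we have $\delta^f=2\delta$. Lemma \ref{duhamel}, Proposition \ref{defect}, \eqref{conv} and Lemma \ref{apriori} give $\Ic\le C\Ic^{\alpha/\beta}+o(\Ic)$. So $\Ic$, $Q$ and $\AV{S^{\beta/q}}$ are bounded, and $\AV{\delta^\beta}\to0$. As this also holds with a larger $\beta$, the fields $Z^\beta$ are uniformly integrable.

We next show that labels mix. Let $\rho(z)=u^f(z)/u(z)$ and $F=\av{\sum_xe^{\la\zeta}u\rho^2}\le\av Z$. Adding an individual with $f$-value $a$ to a site holding $n$ individuals changes $n\rho^2$ by
\[
2\rho a-\rho^2+\frac{(a-\rho)^2}{n+1}.
\]
Removing one changes it by $-(2\rho a-\rho^2)+O(1/(n+1))$. Averaged over the individuals at $z$, the leading terms of a jump from $z$ to $z'$ therefore contribute
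\[
(e^{\la\zeta'}-e^{\la\zeta})\rho(z)^2-e^{\la\zeta'}(\rho(z)-\rho(z'))^2 .
\]
The terms in $\rho(z)^2$ cancel against births, deaths and the motion of the frame, as in \eqref{cons}. Hence, between labelling times,
\[
\Lc F\le-\Big\langle\sum_x\sum_{z'\sim z}e^{\la\zeta'}u(z)(\rho(z)-\rho(z'))^2\Big\rangle+C\Big\langle\sum_x\ \sum_{z'=z\text{ or }z'\sim z}\frac{e^{\la\zeta}u(z)}{n(z')+1}\Big\rangle .
\]
The last integrand is at most $CZ$, and by \eqref{elem} the sites with $|\zeta|>L$ contribute little when $L$ is large. Where $Z\ge\eps$ and $\delta$ is small enough, $u$ is bounded below on $\{|\zeta|\le L+1\}$ in the rows $\Nc(y)$, so $n(z')$ is of order $N$ there. Thus the last integrand tends to zero in $L^1$. By \eqref{lyap}, applied between successive labelling times, so does the first. Where $Z\ge\eps$, the oscillation of $\rho$ over $\{|\zeta|\le L\}$ in the rows $\Nc(y)$ therefore tends to zero in measure. Letting $\eps\to0$ and $L\to\infty$, we get $\delta^f\to0$ in measure, and hence in $L^\beta$.

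For tightness, approximate $p$ in $L^\beta$ by a smooth kernel $g$ that vanishes near time $0$. By Lemma \ref{duhamel} and \eqref{conv}, $\limsup_N\AV{|Z^f-g\star M^f|^\beta}\le C\|p-g\|_\beta^\beta$. By \eqref{conv} again, $g\star M^f$, its time derivative and its spatial difference quotients have bounded expected $L^\beta$ norms. So $g\star M^f$ is tight, by the Kolmogorov--Riesz criterion. Since $g$ and $K$ are arbitrary, $Z^f$ is tight.
\end{proof}

\begin{cor}\label{average}
Let $C_U=\int e^{\alpha\la s}U(s)^2ds$. Suppose that $J=J^N$ is a uniformly bounded random field that vanishes outside $[0,\tau)$, and that $T_N^{-1}\int_0^{T_N}|J_{t+s}-J_t|\,ds\to0$ in measure. Then
\[
\int\av{J(A^f-DZ^f)}\,dt\to0\quad\text{and}\quad\int\av{J(B^f-C_UZ^{\alpha-1}Z^f)}\,dt\to0\qquad\text{in }L^1(\P).
\]
\end{cor}

\begin{proof}
Both differences are at most $C(Z+Z^\alpha)$ in absolute value, so they are uniformly integrable. By the hypothesis on $J$, we may replace them by their averages over a period. The first claim then follows from Lemma \ref{duhamel}. For the second, \eqref{elem} gives
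\[
\big|B^f-Z^{\alpha-1}Z^f\pi_\alpha(cW^2t+\la^{-1}\log Z)\big|\le CZ^{\alpha-1}\delta^f .
\]
The approximating function is continuous in $(Z,Z^f)$ on $\{0\le Z^f\le Z\}$, uniformly in $t$. By Lemma \ref{duhamel} we may freeze $(Z,Z^f)$ over a period, so the averaged difference tends to zero in measure.
\end{proof}

\section{The limiting martingale problem}\label{mart}

\subsection{A multiplicative functional}

The family of a pioneer grows through many microscopic jumps, which merge into a single jump in the limit. We avoid following this growth by using a test function, in the style of Neveu \cite{Nev}, that would be a martingale if there were no crowding.

Let $A=e^{\la(x(s)-cs)}$, where $x(\cdot)$ is a walk on $\Z$ started at $0$ and jumping at rate $1$ in each direction, and $s$ is an independent exponential time of rate $r$. Then $2\E A^a=2r/(2r-\varkappa(a))$ whenever $\varkappa(a)<2r$. So $2\E A=2\E A^\alpha=1$, $A$ has a finite moment of order greater than $\alpha$, and $\log A$ is non-lattice. Under these conditions the equation $\Wc\overset{d}{=}A(\Wc_1+\Wc_2)$, with $\Wc_1,\Wc_2$ independent copies of $\Wc$ that are independent of $A$, has a non-negative solution of mean one. Moreover $v^\alpha\P(\Wc>v)$ has a limit in $(0,\infty)$ as $v\to\infty$ \cite[Theorem 2.2]{Liu}.

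Let $\varphi(s)=\E e^{-s\Wc}$ and $\psi(s)=\varphi(s)-1+s$. The tail estimate gives
\begin{equation}\label{psi}
\psi(s)\sim C_\psi s^\alpha\ \text{ as }s\to0,\qquad|\varphi'(s)+1|+s\varphi''(s)\le Cs^{q-1},
\end{equation}
with $C_\psi\in(0,\infty)$. The relation $\varphi(s)=\E[\varphi(sA)^2]$ is the resolvent form of
\begin{equation}\label{phieq}
\varphi(se^\la)+\varphi(se^{-\la})-2\varphi(s)-\la cs\varphi'(s)+r(\varphi(s)^2-\varphi(s))=0 .
\end{equation}
The constant in our theorems is
\begin{equation}\label{gamma}
\gamma=\kappa\,C_\psi\,I(\alpha)\,C_U .
\end{equation}

Let $X^N_t=\sum_iw_i\delta_{(y_i,e_i)}$, a measure on $\T\times E$. Call a strictly positive function $\theta_s(y,e)$, defined for $s$ in an interval $[0,t]$, \emph{admissible} if it is smooth up to the endpoints between labelling times, and $\theta_{t_l-}(y,e)$ is the mean of $\theta_{t_l}$ after relabelling $(y,e)$.

By Proposition \ref{tight}, any subsequence has a further subsequence along which the fields $Z^f$, for $f$ in a countable dense set containing $1$, converge jointly in law with the times $\tau_K$, $K=2,3,\dots$. By linearity and positivity in $f$, the limits define measures $X_t$ on $\T\times E$ for almost every $t$. We set $X_0=dy\otimes\delta_0$. From now on we write $Z_t(y)$ for the density of the spatial marginal of $X_t$. Corollary \ref{ident} will show that this agrees with the notation of Section \ref{results}.

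\begin{prop}\label{mp}
The process $X$ has a c\`adl\`ag version on $[0,T_0)$. For admissible $\theta$, the process $e^{-X_t(\theta_t)}-\int_0^t\Psi_s\,ds$ is a martingale, where
\[
\Psi=e^{-X(\theta)}\big(-X(\partial_t\theta+D\Delta\theta)+\gamma X(Z^{\alpha-1}\theta^\alpha)\big).
\]
\end{prop}

\begin{proof}
Let $\theta_i=\theta_t(y_i,e_i)$ and $F=\prod_i\varphi(\theta_iw_i)$. Then $|F-e^{-X^N(\theta)}|\le C\sum_iw_i^q$. At a labelling time before $\tau$, the jump of $X^N(\theta)$ has conditional mean zero and variance at most $C\sum_iw_i^q$. By Lemma \ref{apriori}, both of these errors are negligible.

We compute the drift between labelling times. By \eqref{phieq}, the contributions of births, of the motion of the frame, and of the rate-one jumps in $x$ cancel. The deaths and the additional jumps in $x$ of individual $i$ contribute $Fu_i\chi(\theta_iw_i)$, where $u_i$ is the density at its site and
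\[
\chi(s)=\frac{b\big(\psi(se^\la)+\psi(se^{-\la})-2\psi(s)\big)-r\psi(s)}{\varphi(s)} .
\]
The linear part of $\varphi$ has dropped out because $I(1)=0$. Expanding the transverse jumps by Taylor's formula and using \eqref{psi}, we find that before $\tau$,
\[
\frac{W^2\Lc F}F=-\sum_iw_i\big(\partial_t\theta_i+(1+bu_i)\Delta\theta_i\big)+W^2\sum_iu_i\chi(\theta_iw_i)+O\Big(\frac1W+\sum_iw_i^q\Big).
\]
Now $|\chi(s)|\le Cs^\alpha$ on bounded sets, and $\chi(s)\sim C_\psi I(\alpha)s^\alpha$ as $s\to0$. Individuals with $|\zeta|\le L$ have uniformly small weights. By \eqref{elem} and uniform integrability, the others contribute little in $L^1$ when $L$ is large. So we may replace $\chi$ by its leading term. Observe that
\[
W^2\sum_iu_iw_i^\alpha\,g(y_i)f(e_i)=W^2(NW^d)^{1-\alpha}\av{gB^f}.
\]
Approximate $\Delta\theta$ and $\theta^\alpha$ uniformly by finite sums of products $g(t,y)f(e)$. By Lemma \ref{duhamel}, Corollary \ref{average} applies with $J=e^{-X^N(\theta)}g\ind_{[s,t\wedge\tau)}$. Let $\Psi^N$ be $\Psi$ evaluated at the $N$th system, and let $H$ be a continuous function of finitely many of the fields up to time $s$, with $|H|\le1$. Since $0\le F\le1$, optional stopping gives
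\[
\Big|\E\Big[H\Big(e^{-X^N_t(\theta_t)}-e^{-X^N_s(\theta_s)}-\int_{s\wedge\tau}^{t\wedge\tau}\Psi^N_v\,dv\Big)\Big]\Big|\le\frac2K+o(1).
\]

Use Skorokhod's representation and pass to a further subsequence. Then $X^N_t\to X_t$ almost surely for every $t$ in a deterministic set of full measure that contains $0$. The integral above is a continuous function of $\tau$ and of the fields in $L^\beta$, and it is uniformly integrable. So the inequality passes to the limit for $s,t$ in this set. The limiting times $\tau_K$ increase in $K$, and $\P(\tau_K<T_0)\le1/K$. As $\Psi$ is the sum of a bounded term and a non-negative term, taking $H=1$ shows that it is integrable. Letting $K\to\infty$ gives the martingale property on our set of times. Regularising these martingales, for a countable dense family of $\theta$, gives the c\`adl\`ag version. Its total mass is finite, as it is at most $K$ before $\tau_K$.
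\end{proof}

\subsection{The noise}

We have $\gamma\theta^\alpha=\int(e^{-v\theta}-1+v\theta)\,\nu(dv)$. We now use the standard identification of semimartingale characteristics from exponential martingales; see \cite[Theorem II.2.42]{JS}, and \cite[Section 7.2]{Li} for measure-valued processes. It shows that
\[
X_t(\theta_t)-\int_0^tX_s(\partial_s\theta+D\Delta\theta)\,ds
\]
is a purely discontinuous local martingale. Away from the labelling times, $X$ has jumps $v\delta_{(y,e)}$ with compensator $Z_s(y)^{\alpha-1}X_s(dy,de)\,\nu(dv)\,ds$. Take a predictable version of $Z$ and write $v=mZ_s(y)$. By the scaling of $\nu$, the points $(s,y,e,m)$ have compensator
\begin{equation}\label{comp}
Z_s(y)^{-1}X_s(dy,de)\,\nu(dm)\,ds .
\end{equation}
Forget $e$, and add independent Poisson points on $\{Z=0\}$. The resulting point process $\xi$ has compensator $ds\,dy\,\nu(dm)$, so it is Poisson with respect to our filtration. Taking $\theta$ independent of $e$ shows that $Z$ solves \eqref{SHE} in the weak sense, with $\dot\xi$ the compensated sum of the atoms.

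\begin{lem}\label{unique}
Equation \eqref{SHE} has at most one adapted solution with paths in $L^\beta([0,T_0]\times\T)$. Consequently $Z$ has a version that is a predictable function of $\xi$.
\end{lem}

\begin{proof}
Let $g$ be the difference of two solutions with the same noise. Stop at the first time $\tau$ at which an atom exceeds $L$ or $\int_0^t\av{|g_s|^\beta}ds$ reaches $L$. Solving the equation for each Fourier coefficient shows that, before $\tau$, $g$ is the convolution of $e^{-c_Lt}p_t$ with $g$ times the compensated atoms of size at most $L$. Here $c_L=\int_L^\infty m\,\nu(dm)$. Since $\int_0^Lm^\beta\nu(dm)<\infty$, the argument for \eqref{conv} shows that the integrable function $a(t)=\E[\av{|g_t|^\beta};t<\tau]$ satisfies
\[
a(t)\le C\int_0^t(t-s)^{-d(\beta-1)/2}a(s)\,ds .
\]
Iterating gives $a=0$ almost everywhere. Now let $L\to\infty$. The last claim is the Yamada--Watanabe theorem \cite{Kur}.
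\end{proof}

\section{Spines and changes of measure}\label{spines}

We need one more lemma, which is proved in the appendix.

\begin{lem}\label{ac}
Run $k$ independent Brownian motions on $[0,t]$ from fixed points. Add to $\xi$ independent atoms along each path, at rate $ds\,m\,\nu(dm)$. The law of the resulting point process is equivalent to the law of $\xi$.
\end{lem}

\subsection{The spine formula}

Under $\Q^{k,t}$, relabel each spine at the times $t_l$, just as we relabelled individuals. Let $\mathbf a_t\in(\T\times E)^k$ list the positions and labels of the $k$ spines at time $t$.

\begin{prop}\label{spine}
Take any version of $Z$ that is a predictable function of $\xi$. For $t<T_0$ and any non-negative measurable function $F$ of the atoms up to time $t$ and of $\mathbf a\in(\T\times E)^k$,
\[
\E\int F(\xi,\mathbf a)\,X_t^{\otimes k}(d\mathbf a)=\Q^{k,t}\Big[F(\xi,\mathbf a_t)\prod_{i=1}^nZ_{s_i}(y_i)^{j_i-1}\Big].
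\]
\end{prop}

\begin{proof}
For $s\le t$, define $V_s(\mathbf a)$ as follows. Keep $\xi$ up to and including time $s$. From then on, run $k$ independent spines from $\mathbf a$, with relabelling but without splitting, and continue $\xi$ by fresh Poisson atoms together with the atoms laid along these spines. Then $V_s(\mathbf a)$ is the mean of $F$ over this continuation. At a jump $\Delta X_s$ due to an atom, let
\[
\Gamma_s=\sum_{J\subset\{1,\dots,k\},\,|J|\ge2}\ \bigotimes_{j\in J}\Delta X_s\otimes\bigotimes_{j\notin J}X_{s-},
\]
with the factors in their natural order, and put $\Gamma_s=0$ at other times. We claim that
\begin{equation}\label{rec}
\E\int F(\xi,\mathbf a)\,X_t^{\otimes k}(d\mathbf a)=X_0^{\otimes k}(V_0)+\E\sum_{s\le t}\Gamma_s(V_s).
\end{equation}

\emph{Step 1: exponential functionals.} Let $g(s,y)$ be smooth, and either strictly positive or identically zero. Let $\xi_s(g)$ be the compensated sum of $mg$ over the atoms up to time $s$. Then $\Ec_s=\exp(-\xi_s(g)-\gamma\int_0^s\av{g^\alpha})$ is a martingale with all moments finite. Take $F=\Ec_t\prod_jf_j(a_j)$, with each $f_j$ smooth and strictly positive. Since
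\begin{equation}\label{sub}
\int(1-e^{-mg})\,m\,\nu(dm)=\gamma\alpha g^{\alpha-1},
\end{equation}
the Feynman--Kac formula gives $V_s(\mathbf a)=\Ec_s\prod_j\theta^j_s(a_j)$. Here $\theta^j$ is the admissible solution of
\[
\partial_s\theta+D\Delta\theta=\gamma\alpha g^{\alpha-1}\theta,\qquad\theta_t=f_j .
\]
Apply It\^o's formula to $\Ec_s\prod_jX_s(\theta^j_s)$. By \eqref{comp} and \eqref{sub}, the compensator of the covariation of $\Ec$ with $X(\theta^j)$ cancels the drift of $X(\theta^j)$. The terms in which two or more of the factors $X(\theta^j)$ jump add up to $\Gamma_s(V_s)$. Thus
\[
X_s^{\otimes k}(V_s)-\sum_{s'\le s}\Gamma_{s'}(V_{s'})
\]
is a local martingale.

Now let $\tau=\inf\{s:X_s(1)>K\}$, which is a stopping time for $\xi$ by Lemma \ref{unique}. The measure $X_\tau^{\otimes k}-\Gamma_\tau$ is non-negative, and has mass at most $CX_\tau(1)$. The process $\Ec_sX_s(1)$ is a non-negative supermartingale, so $\Ec_\tau X_\tau(1)\ind_{\tau\le t}$ is integrable. By localisation, with dominated and monotone convergence,
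\begin{equation}\label{stopped}
\E\big[X_t^{\otimes k}(V_t);\tau>t\big]+\E\big[(X_\tau^{\otimes k}-\Gamma_\tau)(V_\tau);\tau\le t\big]=X_0^{\otimes k}(V_0)+\E\sum_{s\le t,\ s<\tau}\Gamma_s(V_s),
\end{equation}
and every term is finite.

\emph{Step 2: general functionals.} Each term of \eqref{stopped} is the integral of $F$ against a finite measure on pairs $(\xi,\mathbf a)$. In each, the noise follows its original law up to a stopping time, with a weight known at that time. It is then continued according to an absolutely continuous law, by Lemma \ref{ac}. (For the sum, enumerate the jumps by stopping times.) By the strong Markov property of $\xi$, all the noise marginals are absolutely continuous with respect to the Poisson law. For the same reason, the second measure is carried by $\{\tau(\xi)\le t\}$.

The variables $\xi_t(g)$ generate the $\sigma$-algebra of the atoms up to time $t$, modulo Poisson null sets. By uniqueness of Laplace transforms, \eqref{stopped} therefore holds for every non-negative $F$. Apply it to $F\ind_{\tau(\xi)>t}$. The second term vanishes, and letting $K\to\infty$ gives \eqref{rec} by monotone convergence.

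\emph{Step 3: induction on $k$.} The first term on the right of \eqref{rec} is the part of $\Q^{k,t}$ with no splits. In particular the proposition holds for $k=1$. Since $\Delta X_s=mZ_s(y)\delta_{(y,e)}$, \eqref{comp} shows that the part of the sum in \eqref{rec} indexed by $J$ equals
\[
\int_0^tds\int m^{|J|}\nu(dm)\ \E\int Z_s(y)^{|J|-1}\,V^{+}_s(\mathbf a^J)\,X_s^{\otimes(k-|J|+1)}(d\mathbf a).
\]
Here one coordinate $(y,e)$ of $\mathbf a$ is distinguished, $\mathbf a^J$ repeats it in the positions $J$, and $V_s^+$ is $V_s$ with the atom $(s,y,m)$ added. Apply the induction hypothesis at time $s$ to the inner expectation. The result is precisely the part of the claimed formula in which the last split breaks the block $J$ into singletons. Summing over $J$ completes the proof.
\end{proof}

\begin{cor}\label{ident}
For almost every $(t,y)$, almost surely, $Z_t(y)=\lim_{\eps\to0}Z^{(\eps)}_t(y)>0$.
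\end{cor}

\begin{proof}
Take $k=1$ in Proposition \ref{spine}. For almost every $(t,y)$, $Z_t(y)$ is the density of the law obtained by adding atoms along a Brownian motion run backwards from $(t,y)$. It is positive by Lemma \ref{ac}, with time reversed. Expanding \eqref{Zeps} as a sum over chains of atoms and applying Mecke's formula shows that $Z^{(\eps)}_t(y)$ is the density of the same law restricted to the atoms larger than $\eps$. The result follows by martingale convergence.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{frontthm}]
By Corollary \ref{ident}, every subsequential limit of $Z^N$ is the field defined in Section \ref{frontsec}, and this field is positive. We saw in Section \ref{mart} that it solves \eqref{SHE}. The statement about the profile follows from $\AV{\delta^\beta}\to0$, on letting $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
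Let $G$ be a bounded non-negative function of the atoms up to time $T$. Let $g_j:\T\to[0,1]$ and $f_j:E\to[0,1]$ be continuous, with the $f_j$ in our countable dense set. For almost every $T$, Proposition \ref{spine} and Corollary \ref{ident} give
\begin{equation}\label{final}
\E\Big[G\prod_j\big\langle g_jZ^{f_j}_T/Z_T\big\rangle\Big]=\P^{k,T}\Big[G\prod_jg_j(Y_j(T))f_j(e_j)\Big],
\end{equation}
where $e_j$ is the final label of the $j$th spine. Taking $g_j=f_j=1$ proves the first assertion.

In the $N$th system, condition on the population and on $T$. The mean of the corresponding product over the sample is $\prod_j\av{g_j\rho_j}$, where $\rho_j(y)$ is the value of $u^{f_j}_T/u_T$ at the site $(\lfloor cW^2T\rfloor,y)$. By Theorem \ref{frontthm}, $h^N$ is tight under $\P\otimes dt\otimes dy$. Since $\delta^{f_j}\to0$ and $T$ has a density, the sampled sites are occupied with probability tending to one, and $\rho_j-Z^{N,f_j}_T/Z^N_T\to0$ in measure. Take $G$ to be a bounded continuous function of $T$ and the front up to time $T$. Along each of our subsequences, the expectation for the sample then converges to \eqref{final}, integrated over $T$. So the front and the positions and labels of the sample converge jointly in law.

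The labels contain the ancestral positions. The partitions take finitely many values, so they converge jointly with everything else along further subsequences. Conditionally on the partitions and the other variables, the marks are independent and uniform, with one mark for each block of each $\Pi^N(t_l)$. This property passes to the limit. The limiting partitions are therefore those defined by equality of marks, as they are under $\P^{k,T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conthm}]
Multiply the probabilities of the choices along the forest. An atom $(s,y,m)$ entered by $j\ge1$ lineages contributes $m^jZ^{(\eps)}_s(y)^{j-1}$. The sampled points contribute $\prod_jZ^{(\eps)}_T(Y_j(T))^{-1}$. The branches contribute their Brownian transition densities, and the factor $e^{-c_\eps L}$, where $L$ is their total length in time.

Now sum over the visited atoms using Mecke's formula. Those with $j=1$, together with $e^{-c_\eps L}$, form a Poisson process of rate $ds\,m\ind_{m>\eps}\nu(dm)$ along the branches. Those with $j\ge2$ have intensity $ds\,m^j\ind_{m>\eps}\nu(dm)$. Hence the forest and the atoms larger than $\eps$ have the same law as under the probability measure with density
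\[
\prod_{i=1}^n\ind_{m_i>\eps}\,Z^{(\eps)}_{s_i}(y_i)^{j_i-1}\prod_{j=1}^k\frac1{Z^{(\eps)}_T(Y_j(T))}
\]
with respect to $\Q^{k,T}$. By the definition of $Z$, this converges to \eqref{main} wherever \eqref{main} is positive. Both densities integrate to one, so Scheff\'e's argument gives convergence in $L^1(\Q^{k,T})$.
\end{proof}

\appendix
\section{Remaining proofs}

\begin{proof}[Proof of Lemma \ref{wave}]
Work in original time, with the system
\[
\dot u(x)=\Phi(u(x+1))+\Phi(u(x-1))-2\Phi(u(x))+ru(x)(1-u(x)),\qquad x\in\Z .
\]
It is cooperative, preserves $[0,1]^\Z$ and satisfies the strong comparison principle. Finite exponential moments stay finite, by comparison with a linear system. The identities \eqref{cons}, \eqref{Sa} and \eqref{kato} hold without their transverse terms. So $S_1$ is conserved, and the flow does not increase the distance $\sum_xe^{\la\zeta}|u-\tilde u|$. If $S_1=1$, then $\dot S_q\le\varkappa(q)S_q+I(q)$. For large $L$, the flow over time $1/c$, followed by a unit shift, therefore maps the compact convex set
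\[
\Big\{u\in[0,1]^\Z:\ \sum_xe^{\la x}u(x)=1,\ \sum_xe^{q\la x}u(x)\le L\Big\}
\]
continuously into itself. Schauder's theorem gives a fixed point, that is, a solution $U(x-ct)$ with $U\in C^1$ and the stated sums. Strong comparison gives $0<U<1$.

For $h>0$, the quantity $\sum_xe^{\la\zeta}(U_0-U_h)_+$ is periodic in time, and its derivative is given by \eqref{kato} with $\omega=1$ and $g=\Phi(U_0)-\Phi(U_h)$. The dissipation thus vanishes at almost every time, so the set $\{x:U_0>U_h\}$ is then either empty or all of $\Z$. The second case is impossible, since $e^{\la h}>1$. Hence $U_0\le U_h$, and strong comparison makes the inequality strict.

Finally, averaging \eqref{Sa} over a period gives $\varkappa(a)\int e^{a\la s}U+I(a)\int e^{a\la s}U^2=0$ for $a\in(1,q]$. Divide by $a-1$ and let $a\downarrow1$. Since $\int e^{\la s}U=1$, $\varkappa'(1)=\la(2\sinh\la-c)$ and $I'(1)=2b\la\sinh\la$, we obtain the formula for $D$.
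\end{proof}

\begin{proof}[Proof of Lemma \ref{crowd}]
Let $F=\sum_z(e^{\eps n(z)}-1)$ and $g(n)=n(1+bn/N)$. The jumps across an edge whose endpoints hold $n$ and $n'$ individuals contribute to $\Lc F$ the amount
\[
(e^\eps-1)\Big(-(g(n)-g(n'))(e^{\eps n}-e^{\eps n'})+(1-e^{-\eps})\big(g(n)e^{\eps n}+g(n')e^{\eps n'}\big)\Big).
\]
The first term is non-positive, so
\[
\Lc F\le(e^\eps-1)\sum_zne^{\eps n}\big(r-re^{-\eps}u+(2d+2)\eps(1+bu)\big).
\]
For small fixed $\eps$, the last bracket is negative whenever $u\ge3/2$. Hence $\Lc F$ is at most $Ce^{3\eps N/2}$ times the number of individuals at sites with $u\le3/2$. Since $\E\av{Z_t}\le1$, and by symmetry in $x$, the expected number of individuals with $|x|>cW^2t$ is at most $2NW^d$. The number of remaining sites is polynomial in $N$. By optional stopping, the probability in question is at most $CN^Ce^{3\eps N/2}/(e^{2\eps N}-1)$, which tends to zero.
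\end{proof}

\begin{proof}[Proof of Lemma \ref{ac}]
We use a size-biasing argument; compare \cite{BL}. Call the new law $\Q$, and let $\Q_L$ be the law when only atoms of size at most $L$ are added. First displace each added atom by an independent vector with a bounded density $\varrho$. Given the paths $Y$, the resulting point process is Poisson with intensity
\[
\big(1+m\ind_{m\le L}H_Y(s,y)\big)\,ds\,dy\,\nu(dm),\qquad H_Y(s,y)=\sum_j\varrho(y-Y_j(s)).
\]
Since $\int_0^Lm^2\nu(dm)<\infty$, it has a density $\Lambda_Y$ with respect to the original law. Adding an atom $(s,y,m)$ with $m\le L$ multiplies $\Lambda_Y$ by $1+mH_Y(s,y)$. Let $\Lambda$ be the mean of $\Lambda_Y$ over $Y$.

Under the law with density $\Lambda$, condition on the added atoms, whose sizes are summable. The conditional mean of $\Lambda$ is the mean of $\prod(1+mH_{Y'}(s,y))$ over an independent copy $Y'$, where the product runs over the added atoms. By the Markov property of $Y'$, this is at most the sum of $\prod_iCm_i(s_i-s_{i-1})^{-d/2}$ over all finite time-ordered chains of added atoms, with $s_0=0$. Jensen's inequality and the subadditivity of $v\mapsto v^{\beta-1}$ now give
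\[
\E\Lambda^\beta\le C_L:=\sum_{n\ge0}\Big(C\int_0^Lm^\beta\nu(dm)\Big)^n\int_{0<s_1<\dots<s_n<t}\ \prod_{i=1}^n(s_i-s_{i-1})^{-d(\beta-1)/2}\,ds .
\]
With $a=1-d(\beta-1)/2>0$, the last integral equals $\Gamma(a)^nt^{na}/\Gamma(na+1)$. So $C_L$ is finite, does not depend on $\varrho$, and tends to $1$ as $L\to0$.

Letting $\varrho$ concentrate at $0$ and using weak compactness in $L^\beta$, we see that $\Q_L$ has a density whose $\beta$th moment is at most $C_L$. By H\"older's inequality, this density is positive with probability at least $C_L^{-1/(\beta-1)}$. Finally,
\[
\Q\ge\exp\Big(-kt\int_L^\infty m\,\nu(dm)\Big)\,\Q_L .
\]
Letting $L\to\infty$ shows that $\Q$ is absolutely continuous. Letting $L\to0$ shows that its density is almost surely positive.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBS} J.~Berestycki, N.~Berestycki and J.~Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} 41, 2013.
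\bibitem{BL} Q.~Berger and H.~Lacoin. The continuum directed polymer in L\'evy noise. \emph{J. \'Ec. polytech. Math.} 9, 2022.
\bibitem{BHK1} G.~Birzu, O.~Hallatschek and K.~S.~Korolev. Fluctuations uncover a distinct class of traveling waves. \emph{Proc. Natl. Acad. Sci. USA} 115, 2018.
\bibitem{BHK2} G.~Birzu, O.~Hallatschek and K.~S.~Korolev. Genealogical structure changes as range expansions transition from pushed to pulled. \emph{Proc. Natl. Acad. Sci. USA} 118, 2021.
\bibitem{BMHK} G.~Birzu, S.~Matin, O.~Hallatschek and K.~S.~Korolev. Genetic drift in range expansions is very sensitive to density dependence in dispersal and growth. \emph{Ecol. Lett.} 22, 2019.
\bibitem{CKNB} S.~Chu, M.~Kardar, D.~R.~Nelson and D.~A.~Beller. Evolution in range expansions with competition at rough boundaries. arXiv:1812.09279.
\bibitem{DK} J.~I.~D\'iaz and S.~Kamin. Convergence to travelling waves for quasilinear Fisher--KPP type equations. \emph{J. Math. Anal. Appl.} 390, 2012.
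\bibitem{EK} S.~Eraso and M.~Kardar. Competition at the front of expanding populations. arXiv:2604.01187.
\bibitem{EFHP} A.~Etheridge, R.~Forien, T.~Hughes and S.~Penington. Fluctuations for fully pushed stochastic fronts. arXiv:2604.00128.
\bibitem{EKLRT} A.~M.~Etheridge, T.~G.~Kurtz, I.~Letter, P.~L.~Ralph and T.~Tsui. Looking forwards and backwards: dynamics and genealogies of locally regulated populations. arXiv:2305.14488.
\bibitem{EP} A.~Etheridge and S.~Penington. Genealogies in bistable waves. \emph{Electron. J. Probab.} 27, 2022.
\bibitem{FST} F.~Foutel-Rodier, E.~Schertzer and J.~Tourniaire. Convergence of spatial branching processes to $\alpha$-stable CSBPs: genealogy of semipushed fronts. arXiv:2402.05096.
\bibitem{Hal} O.~Hallatschek, P.~Hersen, S.~Ramanathan and D.~R.~Nelson. Genetic drift at expanding frontiers promotes gene segregation. \emph{Proc. Natl. Acad. Sci. USA} 104, 2007.
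\bibitem{HJP} S.~C.~Harris, S.~G.~G.~Johnston and J.~C.~Pardo. Universality classes for the coalescent structure of heavy-tailed Galton--Watson trees. \emph{Ann. Probab.} 52, 2024.
\bibitem{HJR} S.~C.~Harris, S.~G.~G.~Johnston and M.~I.~Roberts. The coalescent structure of continuous-time Galton--Watson trees. \emph{Ann. Appl. Probab.} 30, 2020.
\bibitem{JS} J.~Jacod and A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.
\bibitem{KR} S.~Kamin and P.~Rosenau. Convergence to the travelling wave solution for a nonlinear reaction-diffusion equation. \emph{Rend. Lincei Mat. Appl.} 15, 2004.
\bibitem{Kur} T.~G.~Kurtz. Weak and strong solutions of general stochastic models. \emph{Electron. Commun. Probab.} 19, 2014.
\bibitem{Lam} D.~Lamberton. \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$. \emph{J. Funct. Anal.} 72, 1987.
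\bibitem{Li} Z.~Li. \emph{Measure-Valued Branching Markov Processes}. Springer, 2011.
\bibitem{Liu} Q.~Liu. On generalized multiplicative cascades. \emph{Stochastic Process. Appl.} 86, 2000.
\bibitem{Nev} J.~Neveu. Multiplicative martingales for spatial branching processes. In \emph{Seminar on Stochastic Processes, 1987}. Birkh\"auser, 1988.
\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140, 1991.
\bibitem{SLB} E.~Saint Loubert Bi\'e. \'Etude d'une EDPS conduite par un bruit poissonnien. \emph{Probab. Theory Related Fields} 111, 1998.
\bibitem{Tou} J.~Tourniaire. A branching particle system as a model of semipushed fronts. \emph{Ann. Probab.} 52, 2024.
\end{thebibliography}

\end{document}
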